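\documentclass{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{maincorol}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theoint}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{step}{Step}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\lag}{\mathfrak{l}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}

\title[Nonradiative solutions with a Coulomb tail]{Rigidity of nonradiative solutions of the critical wave equation with a Coulomb tail}
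\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A solution of the focusing energy-critical wave equation on $\RR^{1+3}$ is \emph{nonradiative} if it is global, bounded in the energy space, and if its energy outside every wave cone vanishes as $t\to\pm\infty$. It is conjectured that the solitary waves are the only nonzero nonradiative solutions.

A nonradiative solution is asymptotic to a sum of solitons. We attach to each outgoing velocity a \emph{charge}, the coefficient of the $1/|x|$ tail that it generates. We prove the conjecture when one of the charges is nonzero, provided that the scales of the solitons are $O(|t|^{1-\delta})$ and that any three aligned nonzero charges have the same sign. There is no assumption of symmetry, size or nondegeneracy. The solitons may have arbitrary profiles, concentrate, and share their velocities.

For nonnegative solutions all these conditions hold automatically, and the only nonzero nonradiative solutions are the traveling ground states. This proves the conjecture in full for the equation $\partial_t^2u-\Delta u=|u|^5$.
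\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study real solutions of the focusing energy-critical wave equation on $\RR^{1+3}$,
\begin{equation}\label{NLW}
\Box u:=\partial_t^2u-\Delta u=u^5,
\end{equation}
such that $\vec u=(u,\partial_tu)$ is continuous with values in $\HHH=\dot H^1\times L^2$ and $u\in L^5_{\rm loc}L^{10}$ (see \cite{KM} for the Cauchy theory). Let $\Sigma$ be the set of nonzero stationary solutions. It contains the ground state $W=(1+|x|^2/3)^{-1/2}$ and infinitely many sign-changing solutions \cite{Ding}, which are not classified. For $|\ell|<1$, let $x_\ell$ be the space coordinate of $(t,x)$ in the Lorentz frame of velocity $\ell$, and $r_\ell=|x_\ell|$. If $Q\in\Sigma$, then $Q_\ell(t,x)=Q(x_\ell)$ is a \emph{solitary wave}. Its tail is $q/r_\ell$, where $q=\frac1{4\pi}\int Q^5$.

We call $u$ \emph{nonradiative} if it is global, bounded in $\HHH$, and
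\begin{equation}\label{NR}
\forall A>0,\qquad \lim_{t\to\pm\infty}\int_{|x|>|t|-A}|\nabla_{t,x}u(t,x)|^2\,dx=0 .
\end{equation}
Solitary waves are nonradiative. Duyckaerts, Kenig and Merle conjectured in \cite{DKM20} that there is no other nonzero example, even if \eqref{NR} is only required for $A=0$. In the form \eqref{NR}, which is the one considered here, the conjecture says that every collision of solitons emits radiation.

For radial solutions this is known, see \cite{DKM13}, and \cite{DKM23,JL} in higher dimensions. Without symmetry, the following results are available.
\begin{itemize}
\item In dimensions $3$ and $5$, the conjecture holds close to a traveling ground state and below twice the energy of $W$. This follows from the exterior energy bounds of \cite{DKM20}.
\item In dimension $3$ it holds for solutions with the compactness property, by Chen, Holmer and Shen \cite{CHS}.
\item In dimension $5$, Martel and Merle \cite{MM18,MM26} proved the inelasticity of collisions of ground states with distinct collinear velocities and convergent scales, under a nonvanishing condition on the parameters and a rate of convergence.
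\end{itemize}
Both time directions are needed, since there are multi-solitons without outgoing radiation \cite{Kadar}. Moreover, an argument confined to the exterior of a large cone cannot succeed, since C\^ote and Laurent \cite{CL} constructed infinite dimensional manifolds of solutions that do not radiate there.

Our starting point is the following result, which refines \cite{DJKM}. It is proved in \cite[Theorem 2.4]{CHS} for all bounded global solutions, with an additional free wave that vanishes under \eqref{NR}.

\begin{theoint}[\cite{CHS}]\label{T:res}
Let $u$ be nonradiative. There exist finite sets $\VVV_\pm\subset\{|\ell|<1\}$ such that any sequence $t_n\to\pm\infty$ has a subsequence along which, in $\HHH$,
\begin{equation}\label{decomp}
\vec u(t_n)=\sum_{j}\Big((\lambda^j_n)^{-\frac12}Q^j_{\ell_j},(\lambda_n^j)^{-\frac32}\partial_tQ^j_{\ell_j}\Big)\Big(0,\frac{\cdot-x_n^j}{\lambda_n^j}\Big)+o(1).
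\end{equation}
Here the sum is finite, $Q^j\in\Sigma$, $\ell_j\in\VVV_\pm$, $x_n^j/t_n\to\ell_j$, $\lambda_n^j/t_n\to0$, and $\frac{\lambda_n^j}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^j}+\frac{|x_n^j-x_n^k|}{\lambda_n^j}\to\infty$ for $j\neq k$.
\end{theoint}

The profiles, and their number, may depend on the subsequence. We will assume a power gain in the bound $\lambda_n^j=o(|t_n|)$:
\begin{equation}\label{H}
\exists\delta\in(0,1],\qquad \lambda_n^j=O(|t_n|^{1-\delta})\ \text{ in all the decompositions \eqref{decomp}.}
\end{equation}
This holds for example if $u$ is bounded in $L^p$ for some $p<6$.

\begin{theo}\label{T:main}
Let $u$ be a nonradiative solution of \eqref{NLW} satisfying \eqref{H}. Then $u$ is smooth, and there exist real numbers $q_\ell$, $\ell\in\VVV_+$, called the charges, such that
\begin{equation}\label{tail}
u(t,x)=\sum_{\ell\in\VVV_+}\frac{q_\ell}{r_\ell}+O(|x|^{-2}),\qquad |x|\geq|t|,\quad |x|\to\infty .
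\end{equation}
Assume furthermore:
\begin{enumerate}
\item\label{i} at least one charge is nonzero;
\item\label{ii} if three distinct velocities with nonzero charges are aligned, then their charges have the same sign.
\end{enumerate}
Then $u$ is a solitary wave.
\end{theo}

Condition \eqref{i} holds as soon as $|x|u(0,x)$ does not tend to $0$ at infinity. Condition \eqref{ii} is empty if there are at most two outgoing velocities, or if they are in general position. We will see that $q_\ell$ is an average of $\int u^5$ around the solitons of velocity $\ell$. As a consequence, a collision involving a ground state is inelastic, whatever the profiles of the other solitons:

\begin{maincorol}\label{C:coll}
Let $u$ be nonradiative. Assume that the scales in \eqref{decomp} are bounded and that no three elements of $\VVV_+$ are aligned. Assume that some $\ell\in\VVV_+$ is carried, in all the decompositions \eqref{decomp} with $t_n\to+\infty$, by exactly one soliton, which has a fixed profile $Q$ with $\int Q^5\neq0$ (for example $\pm W$) and a scale $\lambda_n\geq c>0$. Then $u$ is a solitary wave.
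\end{maincorol}

For nonnegative solutions, no additional assumption is needed:

\begin{theo}\label{T:pos}
Every nonzero, nonnegative, nonradiative solution of \eqref{NLW} is, up to scaling and translation, of the form $W_\ell$. The same holds for all the nonzero nonradiative solutions of $\Box u=|u|^5$, without sign assumption.
\end{theo}

We do not settle the conjecture completely for \eqref{NLW}. We leave open the case where all the charges vanish, the case of aligned charges of mixed signs, the case where \eqref{H} fails, and the version with a single cone.

As in \cite{MM18}, we detect the radiation in a tail of the solution. However, we never linearize around the solitons, about which almost nothing is known. The radiation that we find is produced in the empty region between them, by the interaction of their tails. We show that no motion of the solitons can cancel it. Since this interaction may be of the order of any negative power of $t$, we need a complete expansion of $u$. The main obstacle to such an expansion is that two concentrated solitons could exchange a narrow beam of high frequency that never reaches infinity.

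The paper is organized as follows. Section \ref{S:prel} describes the points where $u$ concentrates. In Section \ref{S:reg} we exclude the beams and prove that $u$ is smooth. Following the idea of the double Duhamel argument (see \cite{Tao}), we use both the retarded and the advanced formula, together with a covering in the spirit of Cartan's lemma. In Section \ref{S:exp} we expand $u$ in almost homogeneous terms. This uses self-similar variables, as in \cite{KM,DJKM}, and the Mellin transform, as in \cite{BVW}. In Section \ref{S:rig} we prove Theorem \ref{T:main}, by studying the complex singularities of the traces of these terms on the light cone. Corollary \ref{C:coll} and Theorem \ref{T:pos} are proved in Section \ref{S:appl}.

\section{Preliminaries}\label{S:prel}
\subsection{Notations}
From now on $u$ is a nonradiative solution, and the constants may depend on it. We write $X=(t,x)$, $r=|x|$, $\jap X=1+|X|$, $S=t\partial_t+x\cdot\nabla$, and $(X|Y)$ for the Minkowski product, with $(X|X)=t^2-r^2$. We let
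$$v_\ell=\frac{(1,\ell)}{\sqrt{1-|\ell|^2}},\quad \partial_\ell=\partial_t+\ell\cdot\nabla,\quad \lag=\tfrac12(|\nabla u|^2-u_t^2)-\tfrac16u^6,$$
so that $r_\ell^2=(X|v_\ell)^2-(X|X)$. To $\ell\in\VVV_\pm$ correspond the \emph{ray} $\{(t,t\ell):\pm t\geq0\}$ and the \emph{sector} $\Gamma_\ell=\{\pm t>0,\ |x-t\ell|<\kappa_0|t|\}$. We take $\kappa_0$ so small that the sectors are well separated from each other and from the light cone. We denote by $d(X)$ the distance to the union of the rays.

By Theorem \ref{T:res}, for all $\kappa>0$, as $|t|\to\infty$,
\begin{gather}
\label{P1}\int_{d\geq\kappa|t|}\big(|\nabla_{t,x}u|^2+u^6\big)\,dx\longrightarrow0,\\
\label{P2}\|\partial_\ell u(t)\|_{L^2(\Gamma_\ell)}+\big\|\big(\Delta u-(\ell\cdot\nabla)^2u+u^5\big)(t)\big\|_{\dot H^{-1}(\Gamma_\ell)}\longrightarrow0 .
\end{gather}
The energy of a free wave concentrates at bounded distance from the light cone. Thus \eqref{NR} implies that the free evolution of $\vec u(t)$ back to time $0$ tends weakly to $0$, and Duhamel's formula can be started from $t=\pm\infty$. In particular
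\begin{equation}\label{Kir}
|u(X)|\leq\frac1{4\pi}\int|u|^5(t\pm|y|,x+y)\frac{dy}{|y|}\quad\text{a.e.},
\end{equation}
and when the integral converges, equality holds without the absolute values.

\subsection{Concentration points}
Fix a small $\eps_0>0$. In particular $\int Q_\ell^6\,dx>2\eps_0$ for all $Q\in\Sigma$, $\ell\in\VVV_\pm$. For $h>0$ and integers $m\geq1$, let
\begin{gather*}
\mm(X,h)=\int_{|y-x|<h}u^6(t,y)\,dy,\qquad \CCC_m(h)=\Big\{X:\mm(X,h)\geq\frac{m+1}2\eps_0\Big\},\\
\varrho_m(X)=\inf\big\{h+|X-Y|:Y\in\CCC_m(h)\big\},\qquad \varrho(X)=\min\big(\varrho_1(X),\jap X/10\big).
\end{gather*}
These functions are $1$-Lipschitz and positive, and $\varrho\leq\varrho_1\leq\varrho_2\leq\cdots$. There is an integer $J$ such that $\CCC_{J+1}(h)$ is empty for all $h$. By \eqref{P1} and the continuity of $u$ in $L^6$,
\begin{equation}\label{P4}
\varrho(X_n)/\jap{X_n}\to0\quad\Longrightarrow\quad|X_n|\to\infty\ \text{ and }\ d(X_n)/|X_n|\to0 .
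\end{equation}

\begin{lemma}\label{L:transp}
There exist $L,T_0>1$ with the following property. Let $X'=X+(t'-t)(1,\ell)$, and let $\mathcal T$ be the set of $(s,y)$ with $s$ between $t$ and $t'$ and $|y-x-(s-t)\ell|<Lh$. If $\mathcal T\subset\Gamma_\ell\cap\{|s|>T_0\}$ and $\|\partial_\ell u\|_{L^1L^2(\mathcal T)}\leq h$, then $\mm(X',Lh)\geq\mm(X,h)-\eps_0/2$.
\end{lemma}
\begin{proof}
Take $0\leq\psi\leq1$ with $\psi=1$ for $|y|\leq h$, $\psi=0$ for $|y|\geq Lh$ and $|\nabla\psi|\leq2/(|y|\log L)$, and center it at $x+(s-t)\ell$. By the equation,
$$\frac d{ds}\int\psi\,(\lag+u_t\partial_\ell u)=-\int\nabla\psi\cdot(\nabla u+\ell u_t)\,\partial_\ell u .$$
The time integral of the right-hand side is $O(1/\log L)$. Testing \eqref{P2} against $\psi u$ and using Hardy's inequality, we get $\int\psi(\lag+u_t\partial_\ell u)=\frac13\int\psi u^6+O(1/\log L)+o(1)$ as $|s|\to\infty$. The lemma follows.
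\end{proof}

Fix $\beta_0<1$ larger than $|\ell|$ for all $\ell\in\VVV_\pm$.

\begin{lemma}\label{L:sep}
There exists $C_0$ such that if $X\in\CCC_m(h)$, $X'\in\CCC_1(h)$, $\beta_0|t-t'|\leq|x-x'|$ and $C_0h\leq|X-X'|\leq\jap X/C_0$, then $X\in\CCC_{m+1}(C_0|X-X'|)$.
\end{lemma}
\begin{proof}
Let $D=|X-X'|$. For large $C_0$, by \eqref{P4}, both points are far from the origin and well inside a sector $\Gamma_\ell$. Move $X'$ with velocity $\ell$ to a point $(t,x'')$. Then $cD\leq|x''-x|\leq2D$, where $c$ depends only on $\beta_0$ and $\ell$. By \eqref{P2}, Lemma \ref{L:transp} applies with the radius $cD/(4L)\geq h$. Hence at time $t$ the ball $B(x'',cD/4)$, which is disjoint from $B(x,h)$, carries a mass at least $\eps_0/2$.
\end{proof}

\begin{lemma}\label{L:count}
Let $\Pi$ be the graph $\{t=\phi(x)\}$ of a $1$-Lipschitz function, and $h>0$. The set $\{X:\dist(X,\Pi)\leq h,\ \varrho(X)\leq h\}$ is covered by $C$ balls of radius $h$, with $C$ independent of $\Pi$ and $h$.
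\end{lemma}
\begin{proof}
Let $C_1$ be large. The points with $\jap X\leq C_1h$ are covered by boundedly many balls. By \eqref{P4}, the others are within $2h$ of a point of $\CCC_1(2h)$ that lies in a very narrow sector around a ray. It is thus enough to bound the size of a $C_1h$-separated set $A$ of such points, close to one ray. Two points of $A$ satisfy $\beta_0|t-t'|\leq|x-x'|$, hence also $|X-X'|\leq\jap X/C_0$, since the sector is narrow.

We claim that for some integers $n_m$, every $A'\subset A$ with at least $n_m$ points meets $\CCC_m(C_0\diam A')$. This holds with $n_1=2$. If $\#A'\geq Cn_m$, then $A'$ has a subset with $n_m$ points and diameter at most $\diam A'/(2C_0^2)$. This subset contains a point $X\in\CCC_m(\diam A'/(2C_0))$. Choose $X'\in A'$ with $|X-X'|\geq\diam A'/2$. Lemma \ref{L:sep} gives the claim for $m+1$. Hence $\#A<n_{J+1}$.
\end{proof}

\subsection{Pointwise bounds}
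Cover $\RR^4$, with bounded overlap, by balls $\BBB$ whose radius $\varrho_\BBB$ is the value of $\varrho/100$ at their center. We call them \emph{cells}. By Lemma \ref{L:count}, a half-cone or a time slice meets $O(1)$ cells of each dyadic size.

\begin{lemma}\label{L:point}
One has $|u|\lesssim\varrho^{-1/2}$. If \eqref{H} holds, then
\begin{equation}\label{decay}
|u(X)|\lesssim\varrho(X)^{-1/2}\big(\jap X^{1-\delta}/\varrho(X)\big)^{1/8}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mm_\BBB=\sup_{X\in3\BBB}\mm(X,\varrho(X)/4)\leq\eps_0$. Strichartz estimates, finite speed of propagation and the bound $\|u^5\|_{L^1L^2}\leq\|u\|_{L^\infty L^6}\|u\|^4_{L^4L^{12}}$ give, by bootstrap, $\|u\|^5_{L^5L^{10}(3\BBB)}\lesssim\mm_\BBB^{1/6}$.

Fix $X$. Let $\tilde u(y)=u(t-|y|,x+y)$, let $K_\BBB$ be the set of $y$ such that $(t-|y|,x+y)\in\BBB$, and let $D_\BBB=\varrho(X)+\dist(X,\BBB)\gtrsim\varrho_\BBB$. Integrating $\partial_t(u^6)$ we get $\int_{K_\BBB}\tilde u^6\lesssim\mm_\BBB^{1/6}$. As in \cite{Gr}, the energy identity then bounds $\nabla\tilde u$, and thus $\tilde u/|y|$, in $L^2(|y|<\varrho(X)/20)$. By H\"older's inequality,
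\begin{equation}\label{Kato}
\int_{K_\BBB}\frac{\tilde u^4}{|y|}\,dy\lesssim\mm_\BBB^{1/12}\frac{\varrho_\BBB}{D_\BBB},\qquad\int_{K_\BBB}|\tilde u|^5\,dy\lesssim\varrho_\BBB^{1/2}.
\end{equation}
Since $\sum_{K_\BBB\neq\emptyset}\varrho_\BBB^{1/2}/D_\BBB\lesssim\varrho(X)^{-1/2}$, \eqref{Kir} yields $|u|\leq T|u|+C\varrho^{-1/2}$, where
$$Tw(X)=\int_{|y|<\varrho(X)/20}(u^4w)(t-|y|,x+y)\frac{dy}{4\pi|y|}.$$
For small $\eps_0$ we have $T\varrho^{-1/2}\leq\frac12\varrho^{-1/2}$ by \eqref{Kato}. Moreover $T$ is a contraction for the norm $\sup_\BBB\|\cdot\|_{L^5L^{10}(\BBB)}$, by Strichartz estimates. Iterating, we obtain the first bound.

Let $b=\varrho^{1/2}|u|$ and $k_\BBB=(\varrho(X)\varrho_\BBB)^{1/2}/D_\BBB$. By \eqref{Kir} and \eqref{Kato},
$$b(X)\lesssim\sum_{K_\BBB\neq\emptyset}\mm_\BBB^{1/12}k_\BBB\sup_\BBB b,\qquad\text{and}\qquad\sum_{K_\BBB\neq\emptyset}k_\BBB^{3/4}\lesssim1 .$$
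The weight $\omega=(\varrho/\jap X^{1-\delta})^{1/8}$ satisfies $\omega(X)\lesssim k_\BBB^{-1/4}\inf_\BBB\omega$. Furthermore $\mm_\BBB\to0$ as $\inf_\BBB\omega\to\infty$. Indeed $\varrho\lesssim\lambda_n^j$ at the center of each soliton in \eqref{decomp}, so by \eqref{H} such cells are at a distance much larger than $\lambda_n^j$ from these centers. Hence $\sup\min(\omega,N)b\leq C+\frac12\sup\min(\omega,N)b$, uniformly in $N$, which gives \eqref{decay}.
\end{proof}

\section{Regularity of nonradiative solutions}\label{S:reg}
In this section we do not assume \eqref{H}.

\begin{prop}\label{P:reg}
The solution $u$ is smooth, and for all $\alpha\in\mathbb N^4$ and $\eps>0$,
$$|\partial^\alpha u(X)|\leq C_{\alpha,\eps}\,\varrho(X)^{-\frac12-|\alpha|}\big(\jap X/\varrho(X)\big)^\eps .$$
\end{prop}
\begin{proof}
Denote by $u_\nu$ and $f_\nu$ the Littlewood--Paley projections in $x$ of $u$ and $u^5$. Fix $\eps\in(0,1/10)$, a large $K$, and a small $\theta$ depending on $\beta_0$. Let $R,\nu_0>0$ be such that $\Theta=\nu_0R$ is large, and let $\Theta_m=\Theta^{\eps10^{m-J}}$, so that $\Theta_{m+1}=\Theta_m^{10}$. For $A\geq1$ define
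\begin{gather*}
\DDD(A)=\big\{(X,\nu):\ \nu\geq A\nu_0,\ \jap X\geq AR,\ \nu\varrho_m(X)\geq A\Theta_m\text{ for }1\leq m\leq J\big\},\\
N(A)=\sup_{\DDD(A)}\frac1{\nu\varrho(X)}\|\nabla_{t,x}u_\nu(t)\|_{L^2(B(x,\theta\varrho(X)))}.
\end{gather*}
On $\DDD(A)$ we have $\nu\varrho\geq\Theta_1$, so $N(1)\lesssim1$. We will prove that for a large constant $B$ and for $\Theta\geq\Theta(A)$,
\begin{equation}\label{gain}
N(BA)\leq C_A\big(\Theta_1^{-1/3}N(A)+\Theta^{-K}\big).
\end{equation}
After finitely many iterations, this gives $N(A)\lesssim\Theta^{-K}$ for some $A=A(K,\eps)$. Taking $\nu=A\nu_0$ and $\jap X=AR$, we see that $\nabla_{t,x}u_\nu$ is $O((\nu\jap X)^{1-K})$ in $L^2(B(x,\theta\varrho(X)))$ as soon as $\nu\varrho(X)\geq C(\nu\jap X)^\eps$. Bounding the lower frequencies by the energy, we obtain by Bernstein's inequality the estimates on the space derivatives of $u$ and $u_t$. The others follow from the equation.

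To prove \eqref{gain}, fix $(X,\nu)\in\DDD(BA)$ and let
$$A_1=B^{1/2}A,\quad h_m=\Theta_m/\nu,\quad Z=\{Y:\jap Y\leq A_1R\},\quad\hat N=N(A)\log\Theta+\Theta^{-K}.$$
\setcounter{step}{0}
\begin{step}[Truncation]
Let $\chi=\prod_m\chi_m$, where $\chi_m=0$ on $\{\varrho_m\leq A_1h_m\}$, $\chi_m=1$ on $\{\varrho_m\geq3A_1h_m\}$ and $|\partial^\alpha\chi_m|\lesssim h_m^{-|\alpha|}$. Then $\chi=1$ on $B(X,\varrho(X)/2)$, and $w=\chi u_\nu$ satisfies
$$\Box w=\chi f_\nu+\sum_mg_m,\qquad|g_m|\lesssim h_m^{-1}|\nabla_{t,x}u_\nu|+h_m^{-2}|u_\nu|,$$
where $g_m$ is supported in $\supp\chi\cap\{\varrho_m\leq3A_1h_m\}$.

Let $\BBB$ be a cell that meets $\supp\chi\setminus Z$. Then $(Y,\nu')\in\DDD(A)$ for $Y\in5\BBB$ and $\nu'\geq\nu/32$. Since $\nu\varrho_\BBB\gtrsim\Theta_1$, the projections are local on $\BBB$, up to errors that are $O(\Theta^{-K})$ after normalization. Using the bound $\|u_{\nu'}\|_{L^2}\lesssim1/\nu'$ for $\nu'>\nu\Theta^K$, we get at each time
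$$\|\nabla_{t,x}u_\nu\|_{L^2(\BBB)}\lesssim\nu\varrho_\BBB\hat N,\qquad\sum_{\nu'\geq\nu/32}\|u_{\nu'}\|_{L^2(3\BBB)}\lesssim\min(\varrho_\BBB\hat N,\nu^{-1}).$$
Now $f_\nu$ is also the projection of $u^5-(u_{<\nu/32})^5$, which by Lemma \ref{L:point} is $O(\varrho_\BBB^{-2}|u_{\geq\nu/32}|)$ on $3\BBB$. Hence
\begin{equation}\label{src1}
\|f_\nu\|_{L^1L^2(\BBB)}\lesssim\min\big(\hat N,(\nu\varrho_\BBB)^{-1}\big).
\end{equation}
A time slice meets $O(1)$ cells of each size. Thus for any ball $B'\subset\RR^4$ of radius $h_m$,
\begin{equation}\label{src2}
\|g_m\|_{L^1(B'\setminus Z)}\lesssim\nu h_m^{5/2}\hat N .
\end{equation}
Finally, Lemma \ref{L:point} and Bernstein's inequality give everywhere the crude bound
\begin{equation}\label{src3}
|\Box w|\lesssim\Theta\varrho^{-5/2}.
\end{equation}
\end{step}
\begin{step}[Choice of a time direction]
For $\omega\in S^2$, let $\Gamma^\pm$ be the $2\theta\varrho(X)$-neighborhood of $\{X\pm s(1,\omega'):s\geq0,\ \omega'\in S^2,\ |\omega'-\omega|\leq2\theta\}$. Call $Y$ \emph{close} if for some $m$ (its type) we have $\varrho_m(Y)\leq3A_1h_m$ and $|Y-X|\leq\Theta_m^5h_m$. We claim that one of the sets $\Gamma^\pm$ contains no close point and does not meet $Z$.

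Since $\varrho_m$ is Lipschitz,
\begin{equation}\label{far}
\varrho_m(Y)\leq3A_1h_m\ \Longrightarrow\ |Y-X|\geq\tfrac12\max\big(\varrho(X),BAh_m\big).
\end{equation}
Assume that $Y^\pm\in\Gamma^\pm$ are close, and let $m$ be the larger of their types. Within $4A_1h_m$ of them we find two points, one in $\CCC_m(4A_1h_m)$ and the other in $\CCC_1(4A_1h_m)$. By \eqref{far}, the segment joining these two points makes an angle $O(\theta+B^{-1/2})$ with $(1,\omega)$, and its length $D$ satisfies $BAh_m\lesssim D\lesssim\Theta_m^6/\nu\ll\jap X$. Lemma \ref{L:sep} yields $m<J$ and $\nu\varrho_{m+1}(X)\lesssim\Theta_m^6\ll\Theta_{m+1}$, a contradiction. So at most one of $\Gamma^\pm$ contains a close point.

As $\jap X\geq B^{1/2}A_1R$, at most one of $\Gamma^\pm$ meets $Z$. If there is a close point, then $\varrho(X)\ll\jap X$. By \eqref{P4}, $X$ is then near a ray, and neither set meets $Z$. The claim follows.
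\end{step}
\begin{step}[Duhamel's formula]
On $B(x,\theta\varrho(X))$, $\nabla_{t,x}u_\nu(t)$ coincides, up to a negligible error, with a projection of $\nabla_{t,x}w(t)$ at frequency $\nu$. Split the latter into half-waves, and into finitely many caps of directions of radius $\theta$. By \eqref{P1}, each piece is given by Duhamel's formula from $+\infty$ as well as from $-\infty$. We use the time direction given by Step 2, and call $\Gamma$ the corresponding set. By stationary phase, the kernel of the formula at a point $X'$ of the ball is bounded, for all $n$, by
$$C_n\,\nu^2|Y-X'|^{-1}(1+\nu\delta(Y))^{-n}.$$
Here $\delta(Y)$ is the distance to the union of the null half-lines issued from $X'$ in the directions defining $\Gamma$. We estimate three contributions in $L^2(B(x,\theta\varrho(X)))$, and divide by $\nu\varrho(X)$.

Outside $\Gamma$ we have $\delta\geq\theta\varrho(X)$. By \eqref{src3} and Lemma \ref{L:count}, this region contributes $O(\Theta(\nu\varrho(X))^{-n})=O(\Theta^{-K})$.

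The set $\Gamma$ meets $O(1+\varrho(X)/h)$ cells of each dyadic size $h$. Those that meet $\supp\chi$ have $h\gtrsim h_1$. By the energy inequality and \eqref{src1}, the contribution of $\chi f_\nu$ on $\Gamma$ is at most
$$\frac C{\nu\varrho(X)}\Big(\frac{\varrho(X)}{h_1}\hat N+\hat N\log\Theta\Big)\lesssim\Theta_1^{-1}\hat N\log\Theta .$$

On $\Gamma\cap\supp g_m$ we have $|Y-X'|\gtrsim D:=\max(\varrho(X),\Theta_m^5h_m)$, by Step 2 and \eqref{far}. By Lemma \ref{L:count}, the part of this set within $2^ih_m$ of the half-cone issued from $X'$ is covered by $O(2^i)$ balls of radius $h_m$. By \eqref{src2}, $g_m$ contributes pointwise $O(\nu^3h_m^{5/2}\hat N/D)$. After normalization this is at most
$$C\nu^2h_m^{5/2}D^{-1/2}\hat N\lesssim\Theta_m^{5/2-3}\hat N\leq\Theta_1^{-1/2}\hat N .$$
This proves \eqref{gain}.\qedhere
\end{step}
\end{proof}

\section{Asymptotic expansion}\label{S:exp}
In this section and the next one we assume \eqref{H}. Since $u$ is smooth, we may use any Lorentz frame. In every frame, the integral of $|\nabla_{t,x}u|^2+u^6$ over $\{|X|\leq T\}$ is $O(T)$.

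\subsection{Confinement of the solitons}
\begin{lemma}\label{L:conf}
Let $0<\sigma<1/2$. Assume that for all $\kappa>0$, $|u|+|X||\nabla_{t,x}u|\leq C_\kappa|X|^{-1/2-\sigma}$ on $\{t\geq|x|,\ d\geq\kappa|X|\}$. Then for $\ell\in\VVV_+$ and $0<\beta<2\sigma$,
\begin{equation}\label{conf}
\int_{\Gamma_\ell\cap\{t\leq T\}}(u^2+d^2u^6)\,dX\lesssim T^{3-\beta}.
\end{equation}
\end{lemma}
\begin{proof}
In the rest frame of $\ell$, let
$$t=e^s\frac{1+|y|^2}{1-|y|^2},\quad x=e^s\frac{2y}{1-|y|^2},\quad m=\frac4{(1-|y|^2)^2},\quad U=e^{s/2}m^{1/4}u .$$
Then $m(U_{ss}+U_s)=\Delta_yU+U^5$. Let $n=m+\frac12y\cdot\nabla m$ and $b=4|y|^2/(1-|y|^2)$, so that $\nabla b=2my$ and $\Delta b=2m+4n$. In this proof, integrals in $y$ contain a cutoff function supported in $\{|y|\leq\kappa\}$, with $\kappa$ small. The sign $\simeq$ means equality up to terms that are $O(e^{-2\sigma s})$ and their derivatives in $s$. Define
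\begin{gather*}
V=\int mU_s\big(y\cdot\nabla U+\tfrac12U\big),\qquad I=\int b\big(\tfrac m2U_s^2+\tfrac12|\nabla U|^2-\tfrac16U^6\big)-\tfrac12\int mU^2,\\
D=\int nU_s^2,\quad H=\int bmU_s^2,\quad Y=\int\big(nU^2+\tfrac13bU^6\big),\quad G=\int bmU^2 .
\end{gather*}
Let $P=\partial_s^2+\partial_s$. Multiplying the equation by $y\cdot\nabla U+\frac12U$, by $bU_s$ and by $bU$, we obtain
$$V'+V\simeq-D,\qquad I'\simeq-2V-H,\qquad I\simeq Y+H-\tfrac14PG .$$
Consequently
\begin{equation}\label{ODE}
PY-\tfrac14P^2G+(\partial_s+1)^2H\simeq2D,\qquad G\lesssim\kappa^2Y,\quad H\lesssim\kappa^2D .
\end{equation}
For $\eta>0$, the function $\varphi=e^{\beta s}/(1+\eta e^{\beta s})$ satisfies $|\varphi''|\leq\beta\varphi'$ and $|\varphi^{(i)}|\lesssim\varphi'\leq\varphi$ for $1\leq i\leq4$. Integrate \eqref{ODE} against $\varphi$, smoothly truncated to $[0,s_1+1]$. For small $\kappa$ this gives
$$\int_1^{s_1}\Big(\frac{1-\beta}2\varphi'Y+\varphi D\Big)ds\leq C+\frac C\eta\int_{s_1}^{s_1+1}(Y+H)\,ds .$$
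The last integral tends to $0$ as $s_1\to\infty$, by \eqref{P1}, H\"older's inequality and $b(0)=0$. Letting then $\eta\to0$, we obtain $\int^\infty e^{\beta s}Y\,ds<\infty$, which implies \eqref{conf}.
\end{proof}

By \eqref{P4}, \eqref{decay}, Proposition \ref{P:reg} and interpolation, the lemma applies for some $\sigma>0$. We deduce, for some $\eta_0>0$,
\begin{equation}\label{rho_d}
\varrho(X)\gtrsim d(X)\quad\text{if }t\geq-|x|,\ |X|\geq1\text{ and }d(X)\geq|X|^{1-\eta_0}.
\end{equation}
Indeed, assume that $\varrho(X)\ll d=d(X)$. By \eqref{P2} and Lemma \ref{L:transp}, a mass $\eps_0/2$ stays at distance of order $d$ from the ray during a time $d$. Thus $d^3\lesssim|X|^{3-\beta}$ by \eqref{conf}, and we can take $\eta_0=\beta/4$.

\subsection{The linear problem}
Let $\Omega=\{t\geq-|x|\}$, the complement of the open past cone. Let $\SSS^k$ be the set of functions $w$ that are smooth on $\Omega$ outside the rays, up to the boundary, and such that for all $\alpha$ and $\eps>0$ there exist $C,M$ with
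$$|\partial^\alpha w|\leq C|X|^{\eps-k-|\alpha|}(|X|/d)^M,\qquad|X|\geq1 .$$
If $w\in\SSS^{k'}$ for some $k'$, it suffices by interpolation to check this for $\alpha=0$. An element of $\SSS^{k'}$ supported in $\{d\leq|X|^{1-\eta}\}$, $\eta>0$, belongs to every $\SSS^k$.

A \emph{term of degree} $-k$ is an element of $\SSS^k$ annihilated by a power of $S+k$. It is \emph{free} if it solves $\Box w=0$ outside the rays. Note that a term is smooth across the light cone. This is how the absence of radiation will be used from now on.

Let $\mathbb H=\{(Y|Y)=1,\ Y_0>0\}$ and $r_Y^2=(X|Y)^2-(X|X)$. The advanced solution whose source is the point charge $\tau^{1-z}$ on the ray $\{\tau Y:\tau>0\}$ is
$$\GGG_z(X,Y)=\frac{((X|Y)+r_Y)^{1-z}}{4\pi r_Y}.$$
For $\ell\in\VVV_+$, write $Y=(\sqrt{1+|y|^2},y)$ in the rest frame of $\ell$. For $\alpha\in\mathbb N^3$ with $\alpha_3\leq1$, let $\Phi^z_{\ell,\alpha}(X)=\partial_y^\alpha\GGG_z(X,Y)|_{y=0}$.

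Let $F$ be homogeneous of degree $-z-2$ in the closed future cone, smooth outside the rays, and $O(d^{-M})$ on $|X|=1$. Extend it across the rays by subtracting from test functions on $\mathbb H$ their Taylor polynomials of order $M$ at the points $v_\ell$. For $\re z>0$, we denote by $\GGG_z[F]$ the advanced solution with this source. It is holomorphic in $z$. By Kirchhoff's formula it is smooth up to the light cone, and it is bounded on $|X|=1$ by powers of $\jap z$ and $1/d$. Its derivatives near the light cone are bounded by powers of $\jap z$.

\begin{lemma}\label{L:mult}
Let $\re z>0$.
\begin{enumerate}
\item Let $w$ be homogeneous of degree $-z$ in the closed future cone and smooth outside the rays, with $|w|+|\Box w|\lesssim d^{-M}$ on $|X|=1$. Then
\begin{equation}\label{mult}
w=\GGG_z[\Box w]+\sum_{\ell,\ |\alpha|\leq M+2}e_{\ell,\alpha}\Phi^z_{\ell,\alpha},\qquad e_{\ell,\alpha}\in\mathbb C .
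\end{equation}
\item The restrictions of the $\Phi^z_{\ell,\alpha}$ to the light cone are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $w$ across the rays in the same way. The d'Alembertian of the extension differs from the extension of $\Box w$ by a distribution supported on the rays. Since $w$ is a symbol of negative order near the light cone, Kirchhoff's formula from time $T\to\infty$ shows that $w$ is the advanced solution. The function $\GGG_z(X,\cdot)$ is an eigenfunction of the Laplacian of $\mathbb H$, which lets us reduce to $\alpha_3\leq1$. This gives \eqref{mult}.

For $\xi$ on the light cone, $\GGG_z(\xi,Y)=2^{1-z}(\xi|Y)^{-z}/(4\pi)$. Take a nontrivial combination, and let $p\neq0$ be the part of highest degree $n$ of its polynomial in $\partial_y$ at some $v_\ell$. Continue it analytically along the complex cone $(\xi|\xi)=0$, up to a generic point of $\{(\xi|v_\ell)=0\}$. The other velocities give regular terms there. In the rest frame of $\ell$, where $\xi=(\xi_0,\xi')$, the leading singularity is a nonzero multiple of $z(z+1)\cdots(z+n-1)p(\xi')\xi_0^{-z-n}$. As $p$ has degree at most $1$ in $\xi_3$, it is not divisible by $\xi'\cdot\xi'$. So the combination is not zero.
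\end{proof}

\begin{prop}\label{P:lin}
Let $w\in\SSS^{k_0}$, $k_0>0$, and $\Box w\in\SSS^{k+2}$, $k>0$. Then $w$ is, modulo $\SSS^k$, a sum of homogeneous terms of degrees $-i$, where $i$ is an integer and $1\leq i<k$.
\end{prop}
\begin{proof}
Let $p(z)=\prod_{1\leq i<k}(z+i)$. It suffices to prove $p(S)w\in\SSS^k$, and to integrate along half-lines. We may assume that $w$ vanishes for $|X|\leq1$. Decreasing $k$ and $k_0$ slightly, we also assume that $k$ is not an integer and that the bounds on $w$ and $\Box w$ hold with $\eps=0$.
\setcounter{step}{0}
\begin{step}[Exterior of the cone]
Let $s>0$, $\omega\in S^2$ and $\partial_\omega=\omega\cdot\nabla$. For $\pm t>0$,
$$\frac d{dt}\int_{x\cdot\omega=s+|t|}(\partial_t\mp\partial_\omega)\partial_\omega w=\int_{x\cdot\omega=s+|t|}\partial_\omega\Box w=O\big((s+|t|)^{-k-1}\big),$$
and the integral on the left tends to $0$ as $t\to\pm\infty$. Hence the functions
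$$G_0(s,\omega)=\int_{x\cdot\omega=s}\partial_\omega^2w(0),\qquad G_1(s,\omega)=\int_{x\cdot\omega=s}\partial_\omega\partial_tw(0)$$
are $O(\jap s^{-k})$. The same holds for their derivatives by $s\partial_s$ and in $\omega$. By the Radon inversion formula,
$$w(0,r\theta)=-\frac1{8\pi^2}\int_{S^2}G_0(r\theta\cdot\omega,\omega)\,d\omega=\int_{-1}^1g(ra,a,\theta)\,da,$$
where $g(s,a,\theta)$ is, up to a constant, the mean of $G_0(s,\cdot)$ on the circle $\{\omega\cdot\theta=a\}$. Taylor's formula for $g(s,\cdot,\theta)$ at $0$ gives $w(0,r\theta)=\sum_{1\leq i<k}c_i(\theta)r^{-i}+O(r^{-k})$, and this expansion can be differentiated. The same formula with $\partial_sG_1$ expands $\partial_tw(0)$ up to $O(r^{-k-1})$. There is no term in $r^{-1}$, because $\int\partial_sG_1\,ds=0$.

Thus the Cauchy data of $\tilde w=p(S)w$ are $O(r^{-k})$ and $O(r^{-k-1})$, and $\Box\tilde w=p(S+2)\Box w$. By Kirchhoff's formula, $|\tilde w|\lesssim\eta^{-k-2}r^{-k}$ for $r-|t|\geq\eta r$. Take $\eta=r^{-\eps}$ and extrapolate radially from $m$ points at mutual distance $\eta r$. The error is $O(\eta^m)$, with $m$ arbitrary. We obtain $|\tilde w|\lesssim|X|^{C\eps-k}$ on $\{|x|\geq|t|\}$, and the corresponding bounds on the derivatives by interpolation.
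\end{step}
\begin{step}[Interior of the cone]
Let $M(z,X)=\int_0^\infty\lambda^{z-1}\tilde w(\lambda X)\,d\lambda$. It is homogeneous of degree $-z$, holomorphic for $\re z<k_0$, and rapidly decreasing on vertical lines. Both $\Box M$ and, by Step 1, the restriction of $M$ to the light cone extend holomorphically to $\re z\leq k-\eps$.

Write \eqref{mult} for $M(z)$, with $0<\re z<k_0$. On the light cone, $\sum e_{\ell,\alpha}(z)\Phi^z_{\ell,\alpha}$ extends holomorphically to $0<\re z\leq k-\eps$, with polynomial growth in $z$, together with its derivatives. Its derivatives at a fixed point $\xi$ are linear forms in the numbers $(2(\xi|v_\ell))^{-z}e_{\ell,\alpha}(z)$, with coefficients polynomial in $z$. By Lemma \ref{L:mult} (2) and analyticity, these forms have full rank for each $z$. By Cramer's rule, $e(z)$ extends meromorphically, with finitely many poles and polynomial growth. At a pole, the leading Laurent coefficient would contradict Lemma \ref{L:mult} (2). So there is none.

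By \eqref{mult}, $M(z,X)$ extends holomorphically to $\re z\leq k-\eps$, with a bound $C\jap z^nd^{-n}$ on $|X|=1$. By the three lines theorem, it is rapidly decreasing on $\re z=k-2\eps$, with constants that are polynomial in $1/d$. Mellin inversion on this line gives $\tilde w\in\SSS^k$.\qedhere
\end{step}
\end{proof}

In particular, free terms of negative degree are homogeneous.

\subsection{Expansion of the solution}
\begin{prop}\label{P:exp}
There exist terms $u_k$ of degree $-k$, $k\geq1$, and $\tilde u\in\SSS^1$ equal to $u$ on $\{d\geq2|X|^{1-\eta_0}\}$, such that $\tilde u-\sum_{k<K}u_k\in\SSS^K$ for all $K$, and
\begin{equation}\label{hier}
\Box u_k=\sum_{k_1+\dots+k_5=k+2}u_{k_1}\cdots u_{k_5}.
\end{equation}
Furthermore $u_1=\sum_{\ell\in\VVV_+}q_\ell/r_\ell$, the bound \eqref{conf} holds for all $\beta<1$, and for $\varphi\in C_0^\infty(0,\infty)$ with $\int\varphi=1$,
\begin{equation}\label{charge}
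4\pi\sqrt{1-|\ell|^2}\,q_\ell=\lim_{T\to\infty}\frac1T\int_{\Gamma_\ell}\varphi(t/T)\,u^5\,dX .
\end{equation}
\end{prop}
\begin{proof}
Let $\tilde u$ be the product of $u$ by a cutoff function that vanishes for $d\leq|X|^{1-\eta_0}$. By \eqref{decay}, \eqref{rho_d} and Proposition \ref{P:reg}, $\tilde u\in\SSS^k$ for some $k>1/2$, and $\Box\tilde u-\tilde u^5$ belongs to every $\SSS^K$. Proposition \ref{P:lin} improves $k$ to $\min(1,5k-2)$, so $\tilde u\in\SSS^1$.

Assume that $\tilde u$ has an expansion modulo $\SSS^K$. Then $\tilde u^5$ has one modulo $\SSS^{K+4}$, so $\Box p(S)\tilde u\in\SSS^{K+4}$ for a polynomial $p$ whose roots are negative integers. Proposition \ref{P:lin} gives the expansion of $\tilde u$ modulo $\SSS^{K+2}$. Identifying the terms yields \eqref{hier}. In particular $u_1$ and $u_2$ are free.

Lemma \ref{L:conf} now applies for all $\sigma<1/2$. Hence $u^T=Tu(T\cdot)$ is $O(T^\eps)$ in $L^2_{\rm loc}$ of the future cone. Moreover $u^T-u_1\to0$ locally uniformly on $\{d\geq T^{-\eta}\}$, for some $\eta>0$. In the formula \eqref{mult} for $u_1$, a term with $\alpha\neq0$ would have an $L^2$ norm at least $cT^{\eta/2}$ on this set. So $u_1=\sum q_\ell/r_\ell$ in the future cone. This extends to $\Omega$, because a free term is determined by its values on the future light cone (see the beginning of Section \ref{S:rig}). We also obtain $u^T\to u_1$ in $L^1_{\rm loc}$. Applying $\Box$ gives \eqref{charge}.
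\end{proof}

This proves \eqref{tail}.

\section{Proof of the rigidity theorem}\label{S:rig}
\subsection{Reduction to a problem on the sphere}
The \emph{trace} of a free term $\psi$ of degree $-k$ is the function $b(\omega)=\psi(1,\omega)$ on $S^2$. We denote by $b_n$ its component on the spherical harmonics of degree $n$, and let $\nu=n+\frac12$, so that $\nu^2=\frac14-\Delta_{S^2}$. If $Y_n$ is such a harmonic and $\tau=t/r$, then
\begin{gather*}
\Box\big(r^{-z}h(\tau)Y_n\big)=r^{-z-2}(L_zh)Y_n,\\
L_z=(1-\tau^2)\partial_\tau^2-2z\tau\partial_\tau+n(n+1)-z(z-1).
\end{gather*}
The operator $L_k$ is symmetric for the weight $(1-\tau^2)^{k-1}$. It has a nonzero kernel in $C^\infty([-1,1])$ only if $n\geq k-1$. The kernel is then spanned by the Gegenbauer polynomial $C^{k-1/2}_{n+1-k}$, which is proportional to the derivative $P_n^{(k-1)}$ of the Legendre polynomial. We normalize it by the value $1$ at $\tau=1$, and call it $p_{k,n}$. Thus
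\begin{equation}\label{ext}
\psi=r^{-k}\sum_{n\geq k-1}p_{k,n}(t/r)\,b_n(x/r),\qquad|x|\geq|t| .
\end{equation}
Together with Lemma \ref{L:mult}, this shows that $\psi$ is determined by its trace. If $b$ is a polynomial, \eqref{ext} therefore holds on all of $\Omega$.

Let $\RRR$ be the space spanned by the polynomials and by the derivatives with respect to $(\zeta,e)\in(1,\infty)\times S^2$ of $(\zeta-e\cdot\omega)^{-1}$, taken at the points $(\zeta_\ell,e_\ell)=(1/|\ell|,\ell/|\ell|)$, $\ell\in\VVV_+\setminus\{0\}$. It consists of rational functions and is stable under $\Delta_{S^2}$. By Lemma \ref{L:mult}, \emph{the trace of any free term belongs to $\RRR$}. This holds in every Lorentz frame, and it is all that we need to know about the motion of the solitons.

Let now $w$ be a term of degree $-k$ such that $f=\Box w$ is homogeneous. Then $\psi'=(S+k)w$ is free. Let $b'\in\RRR$ be its trace. In the exterior of the cone, $w-\psi'\log r$ is homogeneous, and $-\partial_zL_z=2\tau\partial_\tau+2z-1$ maps $p_{k,n}$, for $z=k$, to $(2n+1)p_{k,n}$ plus a polynomial of lower degree. Pairing the equation with $p_{k,n}$, we obtain for $n\geq k-1$
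\begin{equation}\label{solv}
(2n+1)\,b'_n\int_{-1}^1p_{k,n}^2(1-\tau^2)^{k-1}d\tau=\int_{-1}^1f_n(\tau)\,p_{k,n}(1-\tau^2)^{k-1}d\tau,
\end{equation}
where $f_n(\tau)$ is the component of degree $n$ of $\omega\mapsto f(\tau,\omega)$. We will show that the interaction of two tails yields a function $b'$ that does not belong to $\RRR$.

\subsection{The case of one charge}
\begin{lemma}\label{L:parity}
Let $b^1,b^2\in\RRR$ be such that $b^2_n=\nu b^1_n$ for all large $n$. Then $b^2$ is a polynomial.
\end{lemma}
\begin{proof}
For a spherical harmonic $Y$ of degree $n$ and $\zeta=\cosh\xi$, Heine's formula and the integral representation of the Legendre function $Q_n$ give
$$\int_{S^2}\frac{Y(\omega)\,d\omega}{\zeta-e\cdot\omega}=4\pi Y(e)\int_\xi^\infty\frac{e^{-\nu\tau}\,d\tau}{\sqrt{2\cosh\tau-2\zeta}} .$$
In a stereographic coordinate $z$ centered at $e_\ell$, let $D_\mu=\partial_z^\mu$ and $D_{-\mu}=\partial_{\bar z}^\mu$ for $\mu\geq0$. Any derivative of $Y$ at $e_\ell$ is a combination of the $D_\mu Y(e_\ell)$, with coefficients polynomial in $\nu^2$. Multiplication by $\nu^2$ amounts to applying $\partial_\tau^2$ to the density. Thus for $i=1,2$ and large $n$,
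$$\int b^iY=\sum_{\ell,\mu}D_\mu Y(e_\ell)\int e^{-\nu\tau}\rho^i_{\ell,\mu}(\tau)\,d\tau .$$
The sum is finite, and each $\rho^i_{\ell,\mu}$ is the finite part, supported in $\tau\geq\xi_\ell$, of the product of $(\cosh\tau-\zeta_\ell)^{-1/2}$ by a rational function of $\cosh\tau$.

By assumption, the same sum with the densities $\sigma_{\ell,\mu}=\partial_\tau\rho^1_{\ell,\mu}-\rho^2_{\ell,\mu}$ vanishes for large $n$. We claim that all the $\sigma_{\ell,\mu}$ are zero. If not, choose among the velocities with a nonzero density one for which $\xi_\ell$ is minimal. Take $Y=(a\cdot\omega)^n$, where $a=e_\ell+ie'$ and $e'\perp e_\ell$ is the unit vector of azimuth $\varphi$. Then $D_\mu Y(e_\ell)=c_\mu n(n-1)\cdots(n-|\mu|+1)e^{\pm i\mu\varphi}$ with $c_\mu\neq0$. By Watson's lemma, the contribution of $\ell$ is asymptotic to $c(\varphi)\nu^pe^{-\nu\xi_\ell}$, for some $p$ and a nonzero trigonometric polynomial $c$. For generic $\varphi$ we have $|a\cdot e_{\ell'}|<1$ unless $e_{\ell'}=\pm e_\ell$. So all the other contributions are exponentially smaller, except possibly that of $-\ell$, which has the same form with a factor $(-1)^n$. The sum cannot vanish for all large $n$, and the claim follows.

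Hence $\rho^2_{\ell,\mu}=\partial_\tau\rho^1_{\ell,\mu}$. The right-hand side has the same form as the left-hand side, but with an additional factor $\sinh\tau$, which is not a rational function of $\cosh\tau$. Thus $\rho^2_{\ell,\mu}=0$, and $b^2_n=0$ for large $n$.
\end{proof}

Assume that exactly one charge $q=q_\ell$ is nonzero, and work in the rest frame of $\ell$, so that $u_1=q/r$. Call a term \emph{finite} if it is annihilated by $\Pi_N=\prod_{n<N}(\Delta_\omega+n(n+1))$ for some $N$. Products of finite terms are finite. The operator $\Pi_N$ preserves the degree of terms, and commutes with $\Box$ and with multiplication by $r$.

\begin{prop}\label{P:one}
If exactly one charge is nonzero, then all the terms $u_k$ are finite.
\end{prop}
\begin{proof}
Otherwise, let $k\geq2$ be the first index for which $u_k$ is not finite. By \eqref{hier}, for large $N$, $\psi=\Pi_Nu_k$ is free and
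$$\Box\Pi_Nu_{k+2}=5q^4r^{-4}\psi .$$
The trace $b$ of $\psi$ is not a polynomial, since $\psi$ is not finite. We apply \eqref{solv} with $k+2$ instead of $k$. Let $\lambda=k-\frac12$ and $j=n+1-k$, so that $j+\lambda=\nu$. Using twice the identity $(j+\lambda)C_j^\lambda=\lambda(C_j^{\lambda+1}-C_{j-2}^{\lambda+1})$, we find that the coefficient of $C_{j-2}^{\lambda+2}$ in the expansion of $C_j^\lambda$ is $-2\lambda(\lambda+1)/(\nu^2-1)$. Furthermore $C_j^\lambda(1)=\binom{n+k-1}{2k-2}$ and $C_{j-2}^{\lambda+2}(1)=\binom{n+k+1}{2k+2}$. We obtain, for large $n$ and with $c\neq0$,
$$\nu\,(\nu^2-1)\,b'_n=c\,\big(\nu^2-(k-\tfrac12)^2\big)\big(\nu^2-(k+\tfrac12)^2\big)\,b_n .$$
Since $b,b'\in\RRR$ and $\RRR$ is stable under $\nu^2$, Lemma \ref{L:parity} shows that $b$ is a polynomial. This is a contradiction.
\end{proof}

\subsection{The case of several charges}
\begin{prop}\label{P:several}
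If at least two charges are nonzero, then condition \eqref{ii} of Theorem \ref{T:main} fails.
\end{prop}
\begin{proof}
Number the velocities with nonzero charge, and write $q_j,r_j,v_j$ accordingly. Alignment is invariant under Lorentz transformations. After a generic one, we can assume $\ell_1=le_3$ with $l>|\ell_j|$ for $j\neq1$. Let $\gamma=(1-l^2)^{-1/2}$, $\cosh\alpha_1=1/l$ and $\psi=\sum_{j\neq1}q_j/r_j$.

The term $w=u_3+q_1^5r_1^{-3}/6$ satisfies $\Box w=f:=u_1^5-(q_1/r_1)^5$. For $k=3$, \eqref{solv} reads $16b'_n=\int f_nP_n''(1-\tau^2)^2d\tau$. Integrating by parts twice and using the Funk--Hecke formula, we get
\begin{equation}\label{bprime}
b'(\omega)=\frac1{32\pi}\int_{S^2}H(\omega\cdot\theta,\theta)\,d\theta,\qquad H(\tau,x)=\partial_\tau^2\big[(1-\tau^2)^2f(\tau,x)\big].
\end{equation}
\setcounter{step}{0}
\begin{step}[Analytic continuation]
Complete $e_3$ into an orthonormal basis, with $e_1$ of azimuth $\varphi$. Let $R_\alpha$ be the complex rotation given by $R_\alpha e_2=e_2$ and
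$$R_\alpha e_3=\cosh\alpha\,e_3+i\sinh\alpha\,e_1,\qquad R_\alpha e_1=\cosh\alpha\,e_1-i\sinh\alpha\,e_3 .$$
For imaginary $\alpha$, \eqref{bprime} gives
\begin{equation}\label{rot}
32\pi\,b'(R_\alpha e_3)=\int_{S^2}H(\theta_3,R_\alpha\theta)\,d\theta .
\end{equation}
If $x\cdot x=1$ and $\tau\in[-1,1]$, then $r_j^2=1-\tau^2+(\tau-\ell_j\cdot x)^2/(1-|\ell_j|^2)$. This vanishes only when $x\cdot\ell_j/|\ell_j|$ is on the ellipse with foci $\pm1$ and semi-major axis $1/|\ell_j|$. For a real unit vector $e$, the number $e\cdot R_\alpha\theta$ is in the closed elliptic region with the same foci and semi-major axis $\cosh\re\alpha$. Thus \eqref{rot} extends to $0\leq\alpha<\alpha_1$, and the $r_j$ with $j\neq1$ stay away from $0$ up to $\alpha=\alpha_1$.
\end{step}
\begin{step}[The singularity at $\alpha_1$]
Let $\epsilon=\gamma(1-l\cosh\alpha)\to0^+$. At the point $(\theta_3,R_\alpha\theta)$,
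\begin{gather*}
r_1^2=\theta_1^2+\theta_2^2+(\epsilon\theta_3+i\gamma l\sinh\alpha\,\theta_1)^2=\theta_2^2+2\epsilon\theta_1(\gamma\theta_1+i\theta_3)+O(\epsilon^2),\\
|r_1^2|\gtrsim\theta_2^2+\epsilon|\theta_1|+\epsilon^2,\qquad\partial_\tau r_1^2=2i(\gamma\theta_1+i\theta_3)+O(\epsilon).
\end{gather*}
The part of $f$ that contains $r_1^{-p}$, $p\leq4$, contributes to $H$ at most
$$C\sum_{i=0}^2(\theta_1^2+\theta_2^2)^{i}|r_1|^{-p-2i}.$$
Integrating first in $\theta_2$, we see that all these contributions are $O(\epsilon^{-3})$, except the one with $p=4$ and $i=2$. It comes from $5q_1^4r_1^{-4}\psi$, with both derivatives falling on $r_1$. Rescale $\theta_2$ by $\sqrt\epsilon$ and let $s=\gamma+i\theta_3/\theta_1$. By dominated convergence,
$$\lim_{\epsilon\to0}\epsilon^{7/2}b'(R_\alpha e_3)=c\int_{\theta_2=0}|\theta_1|^{-1}s^{-3/2}\,\psi(\theta_3,R_{\alpha_1}\theta)\,d\theta,\qquad c\neq0 .$$
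Since $b'$ is rational, the limit is $0$.
\end{step}
\begin{step}[Computation of the limit]
Let $\xi=(1,R_{\alpha_1}e_3)$, $\omega_j=(\xi|v_j)$ and $\gamma_j=(v_1|v_j)>1$. Note that $\re\omega_j>0$ for $j\neq1$. On the circle $\theta_2=0$ we have $(\theta_3,R_{\alpha_1}\theta)=i\theta_1(v_1-s\xi)$, so that $r_j^2=\theta_1^2(1-(\gamma_j-s\omega_j)^2)$. As $|ds|=d\theta/\theta_1^2$, we obtain
$$\sum_{j\neq1}q_j\int_{\gamma+i\RR}s^{-3/2}\big(1-(\gamma_j-s\omega_j)^2\big)^{-1/2}ds=0 .$$
The line $\omega_j(\gamma+i\RR)$ passes between the points $\gamma_j\pm1$. This is clear if $\ell_j=0$, and it persists for $|\ell_j|<l$ because $r_j$ does not vanish. Folding this line onto $[\gamma_j+1,\infty)$, we get
$$\sum_{j\neq1}q_j\kappa_j\,\omega_j^{1/2}=0,\qquad\kappa_j=\int_{\gamma_j+1}^\infty\frac{d\sigma}{\sigma^{3/2}\sqrt{(\sigma-\gamma_j)^2-1}}>0 .$$
This holds for all $\varphi$, and $\omega_j$ is a positive multiple of $(\ell_1-\ell_j)\cdot R_{\alpha_1}e_3$. Group the indices $j$ according to the direction of $\ell_1-\ell_j$. Within a group, the $\omega_j$ are positive multiples of each other. For the direction $e_3$, $\omega_j$ does not depend on $\varphi$. For any other direction it has simple complex zeros in $\varphi$, which determine that direction. The square roots attached to different groups are thus linearly independent, and the sum over each group vanishes. Hence each group contains charges of both signs. With $\ell_1$, this gives three aligned velocities that violate \eqref{ii}.\qedhere
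\end{step}
\end{proof}

\subsection{Conclusion of the proof}
By Propositions \ref{P:one} and \ref{P:several}, Theorem \ref{T:main} reduces to the following statement.

\begin{prop}\label{P:end}
Assume that, in the rest frame of some $\ell\in\VVV_+$, $u_1=q/r$ and all the $u_k$ are finite. Then $\partial_tu=0$ in this frame.
\end{prop}
\begin{proof}
We first show that the solitons of velocity $\ell$ are almost at rest. We deduce that the $u_k$ are independent of time, and we conclude by unique continuation.
\setcounter{step}{0}
\begin{step}[Virial identities]
Let $\chi=\chi_0(r/t)$, where $\chi_0=1$ on $[0,\kappa/2]$, $\chi_0=0$ on $[\kappa,\infty)$, and $\kappa$ is small. Let $\Lambda u=x\cdot\nabla u+u/2$, let $e=\lag+u_t^2$ be the energy density, and
$$K=\int\chi u_t^2,\qquad V_0=\int\chi u_t\Lambda u,\qquad I=\int\chi\big(r^2e-\tfrac12u^2\big).$$
We have
\begin{align*}
\partial_t(u_t\Lambda u)&=-u_t^2+\dive(\Lambda u\,\nabla u-x\,\lag),\\
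\partial_t(r^2e-\tfrac12u^2)&=-2u_t\Lambda u+\dive(r^2u_t\nabla u).
\end{align*}
On the support of $\nabla\chi$, $u=q/r+O(t^{-2})$ with the corresponding bounds on the derivatives, and the terms quadratic in $q/r$ cancel. Thus $V_0'=-K+O(t^{-2})$ and $I'=-2V_0+O(t^{-1})$. So there is a function $V=V_0+O(1/t)$ with
\begin{equation}\label{vir}
V'=-K,\qquad I(t)=-2\int_1^tV+O(\log t),\qquad t\geq2 .
\end{equation}

Let $g=u-q/r$ and
$$F(T)=\int_T^{2T}\!\!\int\chi\,(g^2+r^2u^6)\,dx\,dt,\qquad F^*(T)=\sum_{|i|\leq3}F(2^iT).$$
By Proposition \ref{P:exp}, $F(T)\lesssim T^{2+\eps}$. Let $\varphi=\varphi_0(t/T)$, where $0\leq\varphi_0\leq1$, $\varphi_0=1$ on $[1,2]$ and $\supp\varphi_0\subset[1/2,4]$. We claim
\begin{equation}\label{coer}
\Big|\int\varphi I\,dt-\iint\varphi\chi\big(r^2u_t^2+\tfrac13r^2u^6+g^2\big)\Big|\leq\eta F^*(T)+CT,
\end{equation}
where $\eta$ is arbitrarily small if $\kappa$ is small.

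Indeed, $|\nabla u|^2=u_t^2+u^6-\frac12\Box u^2$ gives
$$\int\varphi I=\iint\varphi\chi r^2\big(u_t^2+\tfrac13u^6\big)+\iint\Psi u^2,\qquad\Psi=-\tfrac14\Box(r^2\varphi\chi)-\tfrac12\varphi\chi .$$
Since $\Box r^{-2}=-2r^{-4}$, we have $\iint\Psi r^{-2}=0$, so we can replace $u^2$ by $g^2+2qg/r$. Up to bounded terms supported in $\supp\nabla\chi$, which contribute $O(T)$, $\Psi$ equals $\chi(\varphi-r^2\varphi''/4)$. The product of the second term with $g^2$ contributes $O(\kappa^2F^*)$. It remains to bound $\int_{T/2}^{4T}\int_0^{\kappa t}|y|\,dr\,dt$, where $y=r\bar g$ and the bar denotes the spherical mean.

We have $(\partial_t^2-\partial_r^2)y=r\overline{u^5}$, and $|y|+T|\nabla_{t,r}y|\lesssim1/T$ for $\kappa T/100\leq r\leq\kappa t$. Solving this equation in the direction of decreasing $r$, and using H\"older's inequality, we get
$$\int_{T/2}^{4T}|y(t,r)|\,dt\lesssim1+\int_{T/4}^{8T}\!\int_{r<|x|<\kappa T/100}|u|^5\lesssim1+T^{1/6}(F^*)^{5/6}r^{-7/6}.$$
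The region $r\leq1$ contributes $O((TF^*)^{1/2})$. Young's inequality now gives \eqref{coer}.
\end{step}
\begin{step}[Sign of $V$]
We will use the following remark several times. An inequality $F\leq C\eta F^*+G$ can be iterated, since $F$ grows at most polynomially. If $G(T')\leq G_0\max(1,T'/T)^3$ for all $T'$, it yields $F^*(T)\lesssim G_0+1$.

Assume that $V$ takes a negative value. Then $v=-V$ is nondecreasing, with $c\leq v(t)\lesssim t$ for large $t$, and by \eqref{vir}
$$tv(t/2)-C\log t\leq I(t)\leq2tv(t)+C\log t .$$
Since $\iint\varphi\chi r^2u_t^2\lesssim\kappa^2T^2v(4T)$, \eqref{coer} gives $v(T/4)\leq C\kappa^2v(4T)+C_\eps T^\eps$. Iterating, $v(T)\lesssim T^\eps$ for all $\eps>0$.

Let $0<\eps_1<1$. Maximizing $v(T)T^{-\eps_1}$ on half-lines, we find arbitrarily large $T$ such that $v(\lambda T)\leq\lambda^{\eps_1}v(T)$ for all $\lambda\geq1$. For such $T$, \eqref{coer} and the remark give $F^*(T)\lesssim T^2v(T)$. By the definition of $I$,
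$$\int_T^{2T}\!\!\int\chi(\Lambda u)^2\lesssim\int\varphi|I|+F^*(T)+T^2\lesssim T^2v(T).$$
By the Cauchy--Schwarz inequality,
$$T^2v(T)^2\lesssim\Big(\int_T^{2T}|V_0|\Big)^2\lesssim\big(v(2T)-v(T)\big)\,T^2v(T)\lesssim\eps_1T^2v(T)^2,$$
with constants independent of $\eps_1$. This is a contradiction.

Thus $V\geq0$, and $I(t)\leq C\log t-tV(t)$. By \eqref{coer}, first $F(T)\lesssim T\log T$, and then $\int\varphi I\geq-CT\log T$. Hence
\begin{equation}\label{rest}
F(T)\lesssim T\log T,\qquad\int_T^\infty K\leq V(T)\lesssim\frac{\log T}T .
\end{equation}
\end{step}
\begin{step}[Bounds close to the ray]
Fix $\eps>0$ and consider the region $t\approx T$, $T^\eps\leq r\leq cT$, with $c$ small. There we have $\varrho\gtrsim r$. Indeed, by \eqref{rest} the $L^1L^2$ norm of $\partial_\ell u$, in the original frame, is $O(\sqrt{\log T})$ close to the ray for $t\approx T$. If $\varrho\ll r$ at some point, Lemma \ref{L:transp} keeps a mass $\eps_0/2$ at distance of order $r$ from the ray during a time of order $T$. Then $F^*(T)\gtrsim T^{1+2\eps}$, contradicting \eqref{rest}.

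By \eqref{rest} again, $\|g(t)\|_{L^2(r\leq2cT)}\lesssim\sqrt{\log T}$ for some $t\approx T$, and thus for all $t\approx T$. Interpolating with Proposition \ref{P:reg}, we obtain as $T\to\infty$
\begin{equation}\label{near}
r^2u^4=o(1)\ \text{ in this region},\qquad\|u_t\|_{H^1(\{t\approx T,\ r\approx T^\eps\})}\lesssim T^{-\frac12+C\eps}.
\end{equation}
\end{step}
\begin{step}[The terms are independent of time]
Let $\|\cdot\|$ be the norm of $L^2(dt\,dx/r^3)$. For an integer $n\geq1$ and $w\in C_0^\infty(\RR\times(\RR^3\setminus\{0\}))$, we have the Carleman inequality
\begin{equation}\label{Carl}
\|r^{n+\frac12}w\|+\|r^{n+\frac32}w_t\|\leq C_n\|r^{n+\frac52}\Box w\| .
\end{equation}
Indeed, with $\sigma=\log r$ and $h=r^{n+1/2}w$, we have $-r^{n+5/2}\Box w=Ah-2nh_\sigma$, where $A=\partial_\sigma^2+n^2-\nu^2-r^2\partial_t^2$ and $\nu^2=\frac14-\Delta_\omega$. The square of the norm of this function is $\|Ah\|^2+4n^2\|h_\sigma\|^2+4n\|rh_t\|^2$. On each spherical harmonic,
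$$|n^2-\nu^2|\,\|h\|^2\leq\|Ah\|\|h\|+\|h_\sigma\|^2+\|rh_t\|^2 .$$
As $\nu$ is a half-integer, \eqref{Carl} follows.

Assume that some $u_k$ depends on $t$, and take the first one, $u_{k-1}$. By \eqref{hier}, $\psi=\partial_tu_{k-1}$ is a nonzero finite free term of degree $-k$, and $\partial_t\tilde u-\psi\in\SSS^{k+1}$. Let $n\geq k-1\geq2$ be the degree of its trace. By \eqref{ext}, for small $\delta_1>0$ and $T^{1-3\delta_1}\leq r\leq2T^{1-\delta_1}$, $t\approx T$, the function $u_t$ is to leading order a nonzero multiple of $t^{n+1-k}r^{-n-1}b_n(x/r)$.

Apply \eqref{Carl} to $w=\zeta(t/T)^p\,\eta(r)\,u_t$. Here $\zeta\in C_0^\infty(0,\infty)$ is nonnegative and nonzero, $p$ is large, and $\eta$ is a cutoff function to $T^\eps\leq r\leq T^{1-\delta_1}$. We have $\Box u_t=5u^4u_t$, and this term is absorbed by \eqref{near}. The terms where a derivative falls on $\zeta$ carry a factor $r/T\lesssim T^{-\delta_1}$. Since $T^{-\delta_1}\zeta^{p-2}\leq T^{-\delta_1/2}\zeta^p+T^{-p\delta_1/4}$, they are absorbed up to a negligible error. Bounding the left-hand side from below by the contribution of $r\approx T^{1-2\delta_1}$, we obtain
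$$T^{n+1-k+\delta_1}\lesssim T^{n+1-k+\delta_1/2}+T^{-\frac12+C_n\eps}.$$
The two terms on the right come from the outer and the inner cutoff, using \eqref{near} for the latter. As $n+1-k\geq0$, this is absurd for small $\eps$. Hence $\partial_tu_k=0$ for all $k$.
\end{step}
\begin{step}[Unique continuation]
The function $w=u_t$ and its derivatives now decrease rapidly on $\{|x|\geq|t|\}$, and $\Box w=5u^4w$. We show that $w$ vanishes there by the method of Alexakis and Shao \cite{AS}. Write $X=e^sY$ with $(Y|Y)=-1$. Then $h=e^sw$ solves
$$(\partial_s^2-A)h=-5e^{2s}u^4h,$$
where $A$ is independent of $s$ and symmetric for the invariant measure in $Y$. Moreover $e^{2s}u^4\lesssim e^{-2|s|}$. Let $\phi'=2+\tanh s$ and $h_\lambda=e^{\lambda\phi}h$. Split the conjugated operator into its symmetric and antisymmetric parts, and keep only their commutator. For large $\lambda$,
$$\|e^{\lambda\phi}(\partial_s^2-A)h\|_{L^2}^2\geq\iint\big(4\lambda^3\phi'^2\phi''-\lambda\phi^{(4)}\big)h_\lambda^2\gtrsim\lambda^3\iint e^{-2|s|}h_\lambda^2 .$$
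The integrations by parts are justified by the rapid decay of $w$, and by the vanishing of the weight to high order on the cone. The left-hand side is $O(\iint e^{-4|s|}h_\lambda^2)$. Hence $w=0$ for $|x|>|t|$. So the Cauchy data of $w$ vanish, and $w\equiv0$.\qedhere
\end{step}
\end{proof}

\section{Applications}\label{S:appl}
\subsection{Collisions with a charged soliton}
\begin{proof}[Proof of Corollary \ref{C:coll}]
Here \eqref{H} holds with $\delta=1$, so $|u|\lesssim\varrho^{-5/8}$ by \eqref{decay}. By Lemma \ref{L:count}, on each time slice $\int_{\varrho\geq h}|u|^5\lesssim h^{-1/8}$, and the set $\{\varrho\leq h\}$ has measure $O(h^3)$. For large $h$, this set contains the ball of radius $h/2$ around the center of each soliton. The convergence in $L^6$ in \eqref{decomp} therefore gives
$$\int_{\Gamma_\ell\cap\{t=t_n\}}u^5\,dx=\sqrt{1-|\ell|^2}\,\lambda_n^{1/2}\int Q^5+o(1).$$
By \eqref{charge}, $q_\ell\neq0$, and Theorem \ref{T:main} applies.
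\end{proof}

\subsection{Nonnegative solutions}
\begin{proof}[Proof of Theorem \ref{T:pos}]
A nonradiative solution of $\Box u=|u|^5$ is the retarded solution with source $|u|^5$. So it is nonnegative and solves \eqref{NLW}, and it suffices to prove the first assertion. We must check \eqref{H}. Let
$$a(R)=\sup\big\{|X|^{1/2}u(X):|x|\geq|t|,\ |X|\geq R\big\},\qquad\mu(R)=R\,\bar u(0,R).$$
By \eqref{P1} and Proposition \ref{P:reg}, $a(R)\to0$. We have $(\partial_t^2-\partial_r^2)(r\bar u)=r\overline{u^5}$, and $\nabla_{t,r}(r\bar u)$ tends to $0$ along the characteristics $r=R+|t|$. Hence
\begin{equation}\label{mu}
0\leq\mu'(R)=\frac12\int_\RR(r\overline{u^5})(t,R+|t|)\,dt\lesssim a(R)^5R^{-1/2}.
\end{equation}
On the other hand, by the advanced and the retarded formula, $2\mu(R)$ is the integral of $r\overline{u^5}$ over $\{|r-|t||<R<r+|t|,\ \pm t>0\}$. We average this identity over $R$ to control the region $|t|\geq r/2$, and integrate the equality in \eqref{mu} for the region $|t|\leq r/2$. This gives
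\begin{equation}\label{shell}
\int_{|r-|t||<R}\frac{u^5}{R+|X|}\,dX\lesssim\mu(2R).
\end{equation}
By \eqref{Kir} and \eqref{shell}, the mean of $u$ on a ball of radius $cR$ centered at a point $X$ with $|X|=R$ is $O(\mu(4R)/R)$. Interpolating with Proposition \ref{P:reg}, we get $R^{1/2}u(X)\lesssim(R^{-1/2}\mu(4R))^{1/2}$ if $|x|\geq|t|$. By \eqref{mu}, $\mu(R)\lesssim R^{1/4}+a(\sqrt R)^5R^{1/2}$. Thus
$$a(R^2)\lesssim R^{-1/4}+a(R)^{5/2}.$$
Since $a\to0$ and $5/2>2$, $a$ decays like a negative power of $R$. Hence $\mu(R)\lesssim R^{1/2-\sigma}$ for some $\sigma\in(0,1/2)$, and $\int_{|X|<R}u^5\lesssim R^{3/2-\sigma}$ by \eqref{shell}.

A soliton of scale $\lambda_n^j$ in \eqref{decomp} contributes at least $c(\lambda_n^j)^{3/2}$ to this integral, with $R=3|t_n|$. Indeed, the solution rescaled around this soliton converges weakly to $Q^j_{\ell_j}(0)\neq0$ at time $0$, and its time derivative is bounded in $L^2$. So \eqref{H} holds with $\delta=2\sigma/3$.

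The charges are nonnegative by \eqref{charge}. They are not all zero, by \eqref{tail}, since $\mu$ is positive and nondecreasing. By Theorem \ref{T:main}, $u=Q_\ell$ with $Q\geq0$. By \cite{CGS}, $Q$ is equal to $W$ up to scaling and translation.
\end{proof}

\end{document}
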